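\documentclass{amsart}
\usepackage{amssymb,amsmath,amsthm,enumerate}

\newcommand{\Aut}{\mathrm{Aut}}
\newcommand{\Out}{\mathrm{Out}}
\newcommand{\Inn}{\mathrm{Inn}}
\newcommand{\Fix}{\mathrm{Fix}}
\newcommand{\ad}{\mathrm{ad}}
\newcommand{\FP}{\mathrm{FP}}
\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}

\newtheorem{theorem}{Theorem}[section]
\theoremstyle{definition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{context}[theorem]{Context}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{notation}[theorem]{Notation}

\begin{document}

\begin{abstract}
We prove that a group is the outer automorphism group of a finitely presented group if and only if it is recursively presented, possibly on infinitely many generators. The finitely presented group can always be chosen to have Kazhdan's property~(T), and its presentation can be computed. It follows that deciding whether two finitely presented groups have isomorphic outer automorphism groups is $\Sigma^1_1$-complete. The proof glues a finite group to a direct power of a Kazhdan group by finitely many commutation relations, and reads off the automorphisms of the result from a $\mathrm{CAT}(-1)$ complex. The same method shows that every countable group is the outer automorphism group of a Kazhdan group of type $\FP_2$.
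\end{abstract}

\title[Outer automorphism groups of finitely presented groups]{Realizing recursively presented groups as outer automorphism groups of finitely presented Kazhdan groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\maketitle
\tableofcontents

\section{Introduction}

A group is \emph{recursively presented} if it has a presentation $\langle x_0,x_1,\dots \mid R\rangle$ with $R$ recursively enumerable. We do not require it to be finitely generated. A \emph{Kazhdan group} is a countable group with property (T).

Paolini and Rabideau \cite{PR} recently determined the Hausdorff topological groups of the form $\Out(G)$ with $G$ countable: they are the non-Archimedean Polish groups. If $G$ is finitely generated, then $\Out(G)$ is countable and discrete, and Bumagin and Wise \cite{BW} showed that every countable group occurs. The next class to consider is that of finitely presented groups. There are only countably many of these, so some restriction must appear, and it is easy to see that $\Out(G)$ is recursively presented. Our main result says that there is no other restriction, even for Kazhdan groups.

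\begin{theorem}\label{thm:main}
For a group $Q$, the following are equivalent.
\begin{enumerate}[(1)]
\item $Q$ is recursively presented.
\item $Q\cong\Out(G)$ for a finitely presented group $G$.
\item $Q\cong\Out(G)$ for a finitely presented Kazhdan group $G$.
\end{enumerate}
\end{theorem}

For instance, there are finitely presented Kazhdan groups whose outer automorphism group is $(\mathbb Q,+)$, a Pr\"ufer group, the first Grigorchuk group, or any given finitely presented group. The implication (1)$\Rightarrow$(3) comes from the stronger Theorem \ref{thm:stronger}, which computes a finite presentation of $G$ from a recursive presentation of $Q$ and gives a splitting $\Aut(G)=\Inn(G)\rtimes Q$. The construction of \cite{PR} is Borel, and this yields a lower bound for a classification problem. Computability plays the same role here.

\begin{corollary}\label{cor:complexity}
Deciding whether two finite presentations define groups with isomorphic outer automorphism groups is $\Sigma^1_1$-complete. Deciding whether a finite presentation defines a group with trivial outer automorphism group is $\Pi^0_2$-complete. In both cases hardness is witnessed by presentations of Kazhdan groups.
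\end{corollary}

If finite presentability is weakened to its homological version, the restriction on $Q$ disappears.

\begin{theorem}\label{thm:fp2}
Every countable group is the outer automorphism group of a Kazhdan group of type $\FP_2$.
\end{theorem}

Matumoto \cite{Mat} proved that every group is an outer automorphism group. Besides \cite{BW}, realizations of all countable groups include those of Logan \cite{Logan}, by HNN extensions of a fixed triangle group, and of Bruce and Takeishi \cite{BT}, by topological full groups. For Kazhdan groups the subject begins with Paulin's question whether $\Out(G)$ can be infinite. It was answered by Ollivier and Wise \cite{OW} and by Cornulier \cite{Cor}, whose example is finitely presented; see also \cite{BO}. Minasyan \cite{Min} then realized every countable group as $\Out(G)$ with $G$ a simple Kazhdan group, using infinitely many relations. Chifan, Ioana, Osin and Sun \cite{CIOS} realized every finite group with $G$ a hyperbolic Kazhdan group, and every countable group with $G$ an acylindrically hyperbolic Kazhdan group. To our knowledge, the equivalence of (1) and (2) in Theorem \ref{thm:main} is new even without property (T).

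Two difficulties stand in the way of finite presentations. First, if we impose a relation and wish to keep an action of $Q$, we must impose the whole $Q$-orbit of that relation, and this orbit is usually infinite. Second, the usual source of outer automorphisms of finitely presented groups is twisting along a splitting, and Kazhdan groups do not split.

We use a kind of relation that avoids the first difficulty. The statement that two finitely generated subgroups commute consists of finitely many relations, and it is preserved by all automorphisms of the two subgroups. It turns out that relations of this kind can produce property (T) and at the same time remove all unwanted automorphisms. For a group $S$ and subgroups $A_j\leq S^{r_j}$, let $\Aut(S;A_1,\dots,A_k)$ be the group of automorphisms of $S$ which, acting coordinatewise, map each $A_j$ onto itself.

\begin{theorem}\label{thm:gluing}
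Let $S$ be an infinite Kazhdan group which is not torsion-free, and let $A_j\leq S^{r_j}$, $1\leq j\leq k$, be non-trivial finitely generated subgroups. There are a finite group $K$, an integer $N$, and a group $G$ obtained from $K*S^N$ by adding finitely many relations, such that $G$ is a centerless Kazhdan group and
\[
\Aut(G)\cong\Inn(G)\rtimes\Aut(S;A_1,\dots,A_k).
\]
In particular, $\Out(G)\cong\Aut(S;A_1,\dots,A_k)$.
\end{theorem}

Our proof of property (T) uses angles between spaces of invariant vectors, following Dymara and Januszkiewicz \cite{DJ} and Ershov and Jaikin-Zapirain \cite{EJ}. The computation of $\Aut(G)$ is in the tradition of non-positively curved triangles of groups, due to Gersten and Stallings; see \cite[II.12]{BH}, and \cite{CCKW} for Kazhdan examples. To write $Q$ in the form $\Aut(S;A_1,\dots,A_k)$ we combine partial conjugations with Higman's device \cite{Hig} of describing a subgroup as an intersection of finitely generated ones.

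Section \ref{sec:prelim} collects the results we quote. Section \ref{sec:families} constructs the two families of subgroups that will be made to commute. Sections \ref{sec:T} and \ref{sec:aut} establish property (T) and compute the automorphisms, which proves Theorem \ref{thm:gluing}. Section \ref{sec:stab} encodes $Q$, and Section \ref{sec:main} proves the remaining statements.

\section{Preliminaries}\label{sec:prelim}

\begin{notation}
We write $\ad(g)$ for the map $x\mapsto gxg^{-1}$. Given a unitary representation of a group and a subgroup $Z$, we write $\Pi_Z$ for the orthogonal projection onto the $Z$-invariant vectors.
\end{notation}

\begin{fact}[{\cite[Chapters 1 and 2]{BHV}}]\label{fact:T}
A countable group is Kazhdan if and only if each of its affine isometric actions on a Hilbert space has a fixed point. A Kazhdan group is finitely generated, has finite abelianization, and fixes a vertex whenever it acts on a tree without inversions. Quotients and finite direct products of Kazhdan groups are Kazhdan.
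\end{fact}

\begin{fact}\label{fact:embed}
\leavevmode
\begin{enumerate}[(1)]
\item (Higman--Neumann--Neumann; see \cite[IV.3]{LS}.) There is a computable sequence of words $w_i(a,b)$ such that, for every $R$, the map $x_i\mapsto w_i$ embeds $\langle x_0,x_1,\dots\mid R\rangle$ in $\langle a,b\mid R(w_0,w_1,\dots)\rangle$.
\item (Higman \cite{Hig}.) Every finitely generated recursively presented group embeds in a finitely presented group.
\item (Leary \cite{Leary}.) Every countable group embeds in a group of type $\FP_2$.
\end{enumerate}
\end{fact}

A group is of type $\FP_2$ exactly when it is the quotient of a finitely presented group by a perfect normal subgroup. Like finite presentability, this property is preserved by finite free products, by finite direct products, and by adding finitely many relations.

\begin{fact}[Osin]\label{fact:osin}
Every finitely generated group $H$ embeds in a Kazhdan group $S$ obtained from $H*F$, for some finitely generated free group $F$, by adding finitely many relations.
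\end{fact}

\begin{proof}
Let $\Gamma$ be an infinite torsion-free hyperbolic Kazhdan group, such as a torsion-free cocompact lattice in $\mathrm{Sp}(2,1)$. The group $H*\Gamma$ is hyperbolic relative to $H$, and $\Gamma$ is a suitable subgroup in the sense of \cite{Osin}. Apply \cite[Theorem 2.4]{Osin} to a finite generating set of $H$. It gives a quotient $S$ of $H*\Gamma$ in which $H$ embeds, onto which $\Gamma$ maps, and which is hyperbolic relative to $H$. Then $S$ is Kazhdan, and it has a finite presentation relative to $H$ by the definition of relative hyperbolicity.
\end{proof}

\begin{fact}[{\cite[II.12 and II.5]{BH}}]\label{fact:complex}
Consider a simple complex of groups over a finite simply connected simplicial $2$-complex $Z$, and suppose that the local groups embed in their direct limit $G$. Then $G$ acts on a simply connected $2$-complex $\Omega$ with strict fundamental domain $Z$, and the stabilizers of the cells of $Z$ are the local groups. Suppose further that the triangles of $Z$ are metrized as hyperbolic triangles, and that every embedded cycle in the link of a vertex of $\Omega$ has length at least $2\pi$. Then $\Omega$ is a complete $\mathrm{CAT}(-1)$ space.
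\end{fact}

We also use the following standard properties of such a space \cite[II.1 and II.2]{BH}. A finite group of isometries has a fixed point, and fixed sets are closed and convex. If $q$ is the point of a closed convex set $C$ nearest to $w\notin C$, then $\angle_q(w,v)\geq\pi/2$ for all $v\in C\setminus\{q\}$. The angles of a geodesic triangle are at most those of its comparison triangle in $\mathbb H^2$. The angle between two geodesics at a vertex is the minimum of $\pi$ and the distance between their directions in the link.

\section{Two families of subgroups}\label{sec:families}

\begin{definition}
A \emph{relation of length $l\geq2$} among subgroups $Z_1,\dots,Z_n$ of a group is an equation $z_1\cdots z_l=1$, where $1\neq z_m\in Z_{i_m}$ and $i_m\neq i_{m+1}$ for all $m$ modulo $l$.
\end{definition}

\begin{lemma}\label{lem:K}
Let $n\geq15$. For every sufficiently large prime $p$ there is a finite group $K$, generated by distinct subgroups $X_1,\dots,X_n$ of order $p$, such that:
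\begin{enumerate}[(1)]
\item there is no relation of length at most $4$ among the $X_i$;
\item there is $\lambda<6$ such that $\sum_i\Pi_{X_i}\leq\lambda$ in every unitary representation of $K$ without non-zero invariant vectors;
\item the identity is the only automorphism of $K$ which permutes the $X_i$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $V=\mathbb F_p^4$. We first choose $v_1,\dots,v_n\in V$ such that any four are linearly independent and only the scalar maps of $V$ permute the lines $\mathbb F_pv_i$.

For $n$ fixed and $p\to\infty$, there are $(1+o(1))p^{3n}$ ordered $n$-tuples of lines satisfying the first condition. Suppose that $1\neq g\in\mathrm{PGL}_4(\mathbb F_p)$ permutes such a tuple. Any five of the lines form a projective frame, so $g$ fixes at most four of them, and the permutation has at most $(n+4)/2$ cycles. The tuple is determined by $g$, the permutation, and one line from each cycle. Hence there are $O(p^{15+3(n+4)/2})$ such tuples. This is $o(p^{3n})$ because $n\geq15$, so the choice is possible. After rescaling we may assume that $v_5=v_1+v_2+v_3+v_4$. We also assume that $p>n^2$.

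Let $K$ be the free group of rank $4$ in the variety of groups of exponent $p$ and nilpotency class at most $2$. Then $K/[K,K]=V$ and $[K,K]=\Lambda^2V$, the commutator being given by the wedge product. Choose lifts $x_i\in K$ of the $v_i$ with $x_5=x_1x_2x_3x_4$, and put $X_i=\langle x_i\rangle$. The elements $x_1,\dots,x_4$ generate $K$.

\smallskip\noindent(1) Project a relation of length at most $4$ to $V$. By linear independence, no index occurs exactly once, and the relation has the form $x_i^ax_j^bx_i^{-a}x_j^{-b}=1$ with $i\neq j$ and $a,b\neq0$ in $\mathbb F_p$. This is false, since $ab\,v_i\wedge v_j\neq0$.

\smallskip\noindent(2) We may assume that the representation is irreducible and non-trivial. The central subgroup $[K,K]$ acts by a character, which corresponds to an alternating form $\beta$ on $V$. If $\beta=0$, the representation is a non-trivial character of $V$. Its kernel contains at most three of the $v_i$, so $\sum_i\Pi_{X_i}\leq3$.

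Suppose that $\beta\neq0$. Its radical has dimension at most $2$, so it contains at most two of the $v_i$. Let $I$ be the set of the other indices. If $\beta(v_i,v_j)\neq0$, then for $b\neq0$ the element $x_j^b$ carries the $x_i$-invariant vectors into a different eigenspace of $x_i$. Therefore $\Pi_{X_i}\Pi_{X_j}\Pi_{X_i}=p^{-1}\Pi_{X_i}$, and $\|\Pi_{X_i}\Pi_{X_j}\|\leq p^{-1/2}$ (this estimate is from \cite{EJ}). For $i\in I$, the vectors $\beta$-orthogonal to $v_i$ form a hyperplane, which contains at most three of the $v_j$. The norm of $\sum_{i\in I}\Pi_{X_i}$ equals that of the block matrix $(\Pi_{X_i}\Pi_{X_j})_{i,j\in I}$, so it is at most
\[
\max_{i\in I}\sum_{j\in I}\|\Pi_{X_i}\Pi_{X_j}\|\leq3+np^{-1/2}.
\]
Thus $\lambda=5+np^{-1/2}$ works.

\smallskip\noindent(3) An automorphism permuting the $X_i$ acts on $V$ as a scalar $c\neq0$. So it preserves each $X_i$ and sends $x_i$ to $x_i^c$. For $i=5$ this gives $x_1^cx_2^cx_3^cx_4^c=(x_1x_2x_3x_4)^c$. The two sides differ by $\pm\binom c2\sum_{i<j\leq4}v_i\wedge v_j$. Hence $c=1$, and the automorphism fixes the generators.
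\end{proof}

\begin{context}\label{context}
Until the end of Section \ref{sec:aut}, the groups $S,A_1,\dots,A_k$ are as in Theorem \ref{thm:gluing}. Let $N=\max\{9,\,7(r_1+\dots+r_k)\}$ and $E=S^N$. The \emph{support} of an element of $E$ is the set of coordinates at which it is non-trivial. Let $Y_1,\dots,Y_n$ list the following subgroups of $E$.
\begin{enumerate}[(a)]
\item The direct factors $S_1,\dots,S_N$.
\item For each three-element set $T$ of coordinates, the diagonal $\Delta_T$. It consists of the elements which are constant on $T$ and trivial outside $T$.
\item For each $j\leq k$, the copy of $A_j\leq S^{r_j}$ obtained by repeating each of its coordinates seven times, inside a block of $7r_j$ coordinates of $E$. These $k$ blocks are chosen to be disjoint.
\end{enumerate}
Note that $n\geq15$. Fix $K,X_1,\dots,X_n$ and $\lambda$ as in Lemma \ref{lem:K}, for a prime $p$ which does not divide the order of the abelianization of $S$. The choice of $N$, $n$, $K$ and the $X_i$ depends only on $S$ and $r_1,\dots,r_k$.
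\end{context}

\begin{lemma}\label{lem:E}
The $Y_i$ are non-trivial, proper, finitely generated subgroups of $E$, and:
\begin{enumerate}[(1)]
\item there is no relation of length at most $3$ among the $Y_i$;
\item $\sum_i\Pi_{Y_i}\leq n-6$ in every unitary representation of $E$ without non-zero invariant vectors;
\item any $n-1$ of the $Y_i$ generate $E$;
\item the automorphisms of $E$ mapping each $Y_i$ onto itself are exactly the maps $(\psi,\dots,\psi)$ with $\psi\in\Aut(S;A_1,\dots,A_k)$.
\end{enumerate}
\end{lemma}

\begin{proof}
The first assertion is clear.

\smallskip\noindent(1) In a relation of length at most $3$ the indices are distinct, and no coordinate lies in the support of exactly one term. A term of type (c) has support of size at least $7$, disjoint from the supports of the other terms of type (c). Two terms of types (a) and (b) cover at most six coordinates. So no term has type (c).

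The remaining terms have distinct supports, of size $1$ or $3$. This excludes relations of length $2$. It also excludes three factors, two factors with one diagonal, and one factor with two diagonals, since in each case some coordinate is covered only once. We are left with three diagonal terms, with values $s,s',s''\neq1$. Every coordinate in the union of their supports is covered two or three times. As $9$ is odd, some coordinate is covered three times, so $ss's''=1$. As the supports are distinct, some coordinate is covered exactly twice, so one of $ss'$, $s's''$, $ss''$ is trivial. But then one of $s,s',s''$ is trivial, a contradiction.

\smallskip\noindent(2) Since $S_j$ is normal in $E$, the projection $\Pi_{S_j}$ commutes with $E$. The representation is therefore a direct sum of subrepresentations $\mathcal H_J$, for $\emptyset\neq J\subseteq\{1,\dots,N\}$, where $S_j$ acts trivially on $\mathcal H_J$ if $j\notin J$ and has no non-zero invariant vector in $\mathcal H_J$ if $j\in J$. It suffices to find six subgroups $Y_i$ without non-zero invariant vectors in $\mathcal H_J$. If $|J|\geq6$, take six factors. Otherwise fix $j\in J$. At least four coordinates lie outside $J$, so there are at least six triples $T$ with $T\cap J=\{j\}$. For each of them, $\Delta_T$ acts on $\mathcal H_J$ as $S_j$ does.

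\smallskip\noindent(3) If the omitted subgroup is a factor, it lies in the group generated by a diagonal and two other factors.

\smallskip\noindent(4) An automorphism preserving the factors has the form $(\psi_1,\dots,\psi_N)$. It preserves the diagonals exactly when all $\psi_j$ are equal to a single $\psi$. It then preserves the subgroups of type (c) exactly when $\psi\in\Aut(S;A_1,\dots,A_k)$.
\end{proof}

\section{The glued group has property (T)}\label{sec:T}

\begin{definition}\label{def:G}
Let
\[
G=\langle K*E\mid [X_i,Y_i]=1,\ 1\leq i\leq n\rangle.
\]
\end{definition}

Each $X_i$ is cyclic and each $Y_i$ is finitely generated, so only finitely many relations are added to $K*E$. The natural map $G\to K\times E$ shows that $K$, $E$ and the groups $X_i\times Y_i$ embed in $G$, and that $K\cap E=1$.

\begin{proposition}\label{prop:T}
The group $G$ is Kazhdan.
\end{proposition}

\begin{proof}
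Let $G$ act by affine isometries on a Hilbert space. Complexifying if necessary, we assume that the linear part is a unitary representation, and the projections below refer to it. Since $K$ is finite and $E$ is Kazhdan, their fixed sets $\mathcal F_K$ and $\mathcal F_E$ are non-empty closed affine subspaces. We show that they meet.

Let $x\in\mathcal F_K$, $y\in\mathcal F_E$ and $\xi=y-x$. The average of the $X_i$-orbit of $y$ is the point $x+\Pi_{X_i}\xi$. It is fixed by $Y_i$, because $Y_i$ fixes $y$ and commutes with $X_i$. So $(1-\Pi_{X_i})\xi$ is a difference of two $Y_i$-fixed points, and hence a $Y_i$-invariant vector. Its inner product with $\xi$ is the square of its norm, so $\|\Pi_{Y_i}\xi\|\geq\|(1-\Pi_{X_i})\xi\|$. In other words,
\[
\|\xi\|^2\leq\|\Pi_{X_i}\xi\|^2+\|\Pi_{Y_i}\xi\|^2 .
\]
Sum over $i$. Apply Lemma \ref{lem:K}(2) to the orthogonal complement of the $K$-invariant vectors, and Lemma \ref{lem:E}(2) to that of the $E$-invariant vectors. We obtain
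\[
n\|\xi\|^2\leq\lambda\|\xi\|^2+n\|\Pi_K\xi\|^2+(n-6)\|\xi\|^2+n\|\Pi_E\xi\|^2 .
\]
With $\eta=(6-\lambda)/n>0$, this reads
\begin{equation}\label{eq:gap}
\|\Pi_K\xi\|^2+\|\Pi_E\xi\|^2\geq\eta\|\xi\|^2 .
\end{equation}

Suppose that $y$ is the point of $\mathcal F_E$ nearest to $x$. Then $\Pi_E\xi=0$. The point of $\mathcal F_K$ nearest to $y$ is $x+\Pi_K\xi$, and by \eqref{eq:gap} its distance from $y$ is at most $\sqrt{1-\eta}\,\|\xi\|$. The same holds with $K$ and $E$ exchanged. So alternately projecting onto $\mathcal F_E$ and $\mathcal F_K$ produces a sequence whose steps decrease geometrically. Its limit lies in both subspaces, and is therefore fixed by $G$. We conclude by Fact \ref{fact:T}.
\end{proof}

\section{What are the automorphisms of the glued group?}\label{sec:aut}

Let $Z$ be the union of $n$ triangles $[u_K,u_i,u_E]$, $1\leq i\leq n$, glued along their common edge $[u_K,u_E]$. Assign the groups $K$, $E$ and $X_i\times Y_i$ to the vertices $u_K$, $u_E$ and $u_i$. Assign $X_i$ to $[u_K,u_i]$ and $Y_i$ to $[u_E,u_i]$. Assign the trivial group to $[u_K,u_E]$ and to each triangle. This is a simple complex of groups with direct limit $G$. Let $\Omega$ be the complex given by Fact \ref{fact:complex}. We call the translates of $[u_K,u_E]$ \emph{spines}, and all other edges \emph{sides}.

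Metrize each triangle as the hyperbolic triangle with angles $\pi/5$ at $u_K$, $\pi/4$ at $u_E$ and $\pi/2$ at $u_i$. Let $\ell$, $\ell_K$ and $\ell_E$ be the lengths of $[u_K,u_E]$, $[u_K,u_i]$ and $[u_E,u_i]$ respectively. Then
\[
\cosh\ell=\cot(\pi/5)\cot(\pi/4),\qquad \ell<\ell_K+\ell_E .
\]

\begin{lemma}\label{lem:geometry}
\leavevmode
\begin{enumerate}[(1)]
\item $\Omega$ is a complete $\mathrm{CAT}(-1)$ space.
\item If a non-trivial subgroup of $G$ has a fixed point, its fixed set is a tree consisting of vertices and sides.
\item $\Fix(K)=\{u_K\}$ and $\Fix(E)=\{u_E\}$.
\item If $w$ is a translate of $u_K$ and $d(u_E,w)\leq\ell$, then $w\in Eu_K$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) The link of $u_K$ is a bipartite graph with edges of length $\pi/5$. Its vertices are the elements $g\in K$, corresponding to spines, and the cosets $gX_i$, corresponding to sides. The element $g$ is joined to each $gX_i$. An embedded cycle with $2l$ edges gives a relation of length $l$ among the $X_i$. By Lemma \ref{lem:K}(1), it has at least $10$ edges. In the same way, by Lemma \ref{lem:E}(1), an embedded cycle in the link of $u_E$ has at least $8$ edges, each of length $\pi/4$. The link of $u_i$ is a complete bipartite graph with edges of length $\pi/2$. So Fact \ref{fact:complex} applies.

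\smallskip\noindent(2) An element which preserves a cell fixes it pointwise, and spines and triangles have trivial stabilizers. The fixed set is thus a convex subcomplex made of vertices and sides, hence a tree.

\smallskip\noindent(3) If $E$ fixed a second point, it would fix an edge at $u_E$. But the stabilizers of these edges are proper subgroups of $E$. The argument for $K$ is the same.

\smallskip\noindent(4) Suppose that $w\notin Eu_K$. Then no cell contains both $u_E$ and $w$, so their open stars are disjoint. The triangles have a right angle at the third vertex. Hence these stars contain the open balls of radius $\ell_E$ about $u_E$ and of radius $\ell_K$ about $w$. So $d(u_E,w)\geq\ell_E+\ell_K>\ell$.
\end{proof}

\begin{lemma}\label{lem:vertexgroups}
Let $\varphi\in\Aut(G)$. Then $\varphi(E)$ is conjugate to $E$, and $\varphi(K)$ is conjugate to $K$.
\end{lemma}

\begin{proof}
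Take a non-trivial element $s\in S_2$ of finite order. By Lemma \ref{lem:geometry}(2), the set $\Fix(\varphi(s))$ is a tree. The Kazhdan group $\varphi(S_1)$ centralizes $\varphi(s)$, so it acts on this tree and fixes a vertex. Now $\Fix(\varphi(S_1))$ is a tree too. It is preserved by the Kazhdan group $\varphi(E)$, since $S_1$ is normal in $E$. Therefore $\varphi(E)$ fixes a vertex.

The group $E$ is infinite and has no quotient of order $p$. So $\varphi(E)$ is not conjugate into $K$, and if it is conjugate into $X_i\times Y_i$, then it is conjugate into $Y_i$. In all cases $\varphi(E)\leq gEg^{-1}$ for some $g$. Likewise $\varphi^{-1}(E)\leq hEh^{-1}$ for some $h$. With $f=\varphi(h)g$ we get
\[
E\leq\varphi(h)\varphi(E)\varphi(h)^{-1}\leq fEf^{-1}.
\]
So $E$ fixes $fu_E$, and $f\in E$ by Lemma \ref{lem:geometry}(3). Both inclusions are therefore equalities.

It follows that $\varphi$ preserves the normal closure of $E$, which is the kernel of the retraction $G\to K$. Hence this retraction maps $\varphi(K)$ onto $K$. It maps the conjugates of $E$ and of $X_i\times Y_i$ onto groups of order at most $p$. So a vertex fixed by the finite group $\varphi(K)$ must be a translate of $u_K$. Comparing orders, $\varphi(K)$ is the whole stabilizer of this vertex.
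\end{proof}

\begin{proposition}\label{prop:rigid}
After composing with an inner automorphism, every $\varphi\in\Aut(G)$ fixes $K$ pointwise and maps $E$ and each $Y_i$ onto itself.
\end{proposition}

\begin{proof}
By Lemma \ref{lem:vertexgroups}, we may assume that $\varphi(E)=E$, and that $\varphi(K)$ is the stabilizer of a translate $w$ of $u_K$. Write $v=u_E$. Since $K\cap E=1$, the group $\varphi(X_i)$ fixes $w$ but not $v$, and $\varphi(Y_i)$ fixes $v$ but not $w$.

Let $q_i$ be the point of $\Fix(\varphi(Y_i))$ nearest to $w$. The group $\varphi(X_i)$ preserves $\Fix(\varphi(Y_i))$ and fixes $w$, so it fixes $q_i$. Thus $q_i\notin\{v,w\}$, and $\angle_{q_i}(w,v)\geq\pi/2$. The segment $[w,q_i]$ is fixed by $\varphi(X_i)$, so it starts along a side $e_i$ fixed by $\varphi(X_i)$. Similarly, $[v,q_i]$ starts along a side $e_i'$ fixed by $\varphi(Y_i)$. Call $i$ \emph{good} if
\[
\angle_w(v,q_i)\geq\pi/5\qquad\text{and}\qquad\angle_v(w,q_i)\geq\pi/4 .
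\]

\smallskip\noindent\underline{\emph{Claim 1}}. If $i$ is good, then $d(v,w)\leq\ell$. If moreover $d(v,w)=\ell$, then $\angle_w(v,q_i)=\pi/5$ and $d(w,q_i)=\ell_K$.

\smallskip\noindent\emph{Proof.} The comparison triangle of $(w,v,q_i)$ in $\mathbb H^2$ has angles $\alpha\geq\pi/5$, $\beta\geq\pi/4$ and $\gamma\geq\pi/2$. In particular it is non-degenerate, and $\alpha,\beta$ are acute. By the dual law of cosines,
\[
\cosh d(v,w)=\frac{\cos\alpha\cos\beta+\cos\gamma}{\sin\alpha\sin\beta}\leq\cot\alpha\cot\beta\leq\cosh\ell .
\]
Equality forces $(\alpha,\beta,\gamma)=(\pi/5,\pi/4,\pi/2)$. The comparison triangle is then congruent to the triangles of $\Omega$, and the claim follows.

\smallskip\noindent\underline{\emph{Claim 2}}. Some $i$ is good.

\smallskip\noindent\emph{Proof.} Two distinct sides at $w$ make an angle of at least $2\pi/5$. So at most one side at $w$ makes an angle less than $\pi/5$ with $[w,v]$. Its stabilizer has order $p$, and so contains $\varphi(X_i)$ for at most one $i$. Hence there is $i_0$ such that the first inequality holds for all $i\neq i_0$.

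Similarly, at most one side $e'$ at $v$ makes an angle less than $\pi/4$ with $[v,w]$. If there is none, we are done. Otherwise, note that the stabilizer of $e'$ is a proper subgroup of $E$, while the groups $\varphi(Y_i)$ with $i\neq i_0$ generate $E$, by Lemma \ref{lem:E}(3). So $e'_i\neq e'$ for some $i\neq i_0$, and this $i$ is good.

\medskip
By the two claims and Lemma \ref{lem:geometry}(4), we have $w\in Eu_K$. After composing $\varphi$ with conjugation by an element of $E$, we may assume that $w=u_K$. Thus $\varphi(K)=K$ and $\varphi(E)=E$.

Define $q_i$ and $e_i$ as above for this new $\varphi$. Now $[v,w]$ is a spine. It makes an angle of at least $\pi/5$ with every side at $w$, and of at least $\pi/4$ with every side at $v$. So every $i$ is good, and the equality case of Claim 1 applies. The side $e_i$ makes an angle of exactly $\pi/5$ with $[u_K,u_E]$, so $e_i=[u_K,u_j]$ for some $j=j(i)$. Since $d(u_K,q_i)=\ell_K$, we have $q_i=u_j$. Therefore $\varphi(X_i)=X_j$. Also $\varphi(Y_i)$ fixes $[u_E,u_j]$, so $\varphi(Y_i)\leq Y_j$.

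In particular $\varphi$ permutes the $X_i$. By Lemma \ref{lem:K}(3), it is the identity on $K$. So $j(i)=i$, and $\varphi(Y_i)\leq Y_i$ for all $i$. The same argument applies to $\varphi^{-1}$ and gives $\varphi(Y_i)=Y_i$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:gluing}]
Let $G$ be as in Definition \ref{def:G}. It is Kazhdan by Proposition \ref{prop:T}. An automorphism of $E$ which maps each $Y_i$ onto itself respects the defining relations, so it extends to an automorphism of $G$ fixing $K$ pointwise. These extensions form a subgroup $\mathcal A\leq\Aut(G)$, and $\mathcal A\cong\Aut(S;A_1,\dots,A_k)$ by Lemma \ref{lem:E}(4). By Proposition \ref{prop:rigid}, we have $\Aut(G)=\Inn(G)\mathcal A$.

Suppose that $\ad(g)\in\mathcal A$. Then $g$ normalizes $K$ and $E$, so it fixes $u_K$ and $u_E$ by Lemma \ref{lem:geometry}(3). Hence $g\in K\cap E=1$. This shows both that $G$ is centerless and that $\Inn(G)\cap\mathcal A=1$.
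\end{proof}

\section{Countable groups as stabilizers of subgroups}\label{sec:stab}

Let $Q$ be a countable group. We construct a finitely generated group $D(Q)$ such that $Q$ can be recovered from \emph{any} finitely generated group containing $D(Q)$. No information about the automorphisms of the larger group is needed.

\begin{definition}\label{def:D}
Embed $Q$ in a two-generator group $H$ by Fact \ref{fact:embed}(1). Let $H_1,H_2$ be copies of $H$, let $\langle c_1,c_2\rangle$ be free of rank two, and put
\[
P=(H_1*_QH_2)*\langle c_1,c_2\rangle .
\]
Thus $H_1\cap H_2=Q$ in $P$. Let $c_3,\dots,c_6$ be the generators of $H_1$ and $H_2$. Let $P^\circ=\{a^\circ:a\in P\}$ be a second copy of $P$, and let $W=P^\circ*\langle t\rangle$, where $t$ has order $2$. For $a\in P$, let $\alpha_a\in\Aut(W)$ be the partial conjugation which fixes $P^\circ$ pointwise and sends $t$ to $(a^\circ)^{-1}ta^\circ$. The map $a\mapsto\alpha_a$ is an injective homomorphism, and we set
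\[
D(Q)=W\rtimes_\alpha P .
\]
\end{definition}

In $D(Q)$, the conjugates of $\langle t\rangle$ by elements of $P$ generate their free product, and $P$ permutes them freely. Hence $\langle P,t\rangle=P*\langle t\rangle$. The group $D(Q)$ is finitely generated, and a recursive presentation of it can be computed from a recursive presentation of $Q$.

\begin{lemma}\label{lem:partial}
Every automorphism $\psi$ of $W$ fixing $P^\circ$ pointwise is of the form $\alpha_a$.
\end{lemma}

\begin{proof}
The involution $\psi(t)$ is conjugate into one of the free factors. It is not conjugate into $P^\circ$, since the normal closure of $P^\circ$ is a proper subgroup of $W$. So $\psi(t)=hwtw^{-1}h^{-1}$, where $h\in P^\circ$, and $w$ is either empty or a reduced word which begins with $t$ and ends in $P^\circ$. Put $u=wtw^{-1}$, so that $P^\circ$ and $u$ generate $W$.

The word $u$ is reduced, and it begins and ends with $t$. So every alternating product of $u$ and non-trivial elements of $P^\circ$ is reduced as written. If $w$ were non-empty, the reduced form of every element of $\langle P^\circ,u\rangle\setminus P^\circ$ would contain $t$ at least three times, and we would have $t\notin\langle P^\circ,u\rangle$. Thus $w$ is empty and $\psi(t)=hth^{-1}$.
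\end{proof}

\begin{proposition}\label{prop:stab}
Let $S$ be a finitely generated group containing $D(Q)$. There are non-trivial finitely generated subgroups $A_1\leq S^7$, $A_2,\dots,A_5\leq S$ and $A_6\leq S^2$ such that $a\mapsto\ad(a)$ is an isomorphism from $Q$ onto $\Aut(S;A_1,\dots,A_6)$.
\end{proposition}

\begin{proof}
Let $s_1,\dots,s_m$ generate $S$. The elements $f_i=c_1^ic_2c_1^{-i}$, $1\leq i\leq m$, freely generate a subgroup $F\leq P$. Inside $P*\langle t\rangle$, the subgroup $B=\langle P,tFt\rangle$ is the free product $P*tFt$. So there is a surjective homomorphism $\rho:B\to S$ which is the inclusion on $P$ and sends $tf_it$ to $s_i$. Put
\begin{gather*}
A_1=\langle(c_1^\circ,\dots,c_6^\circ,\,c_1^\circ c_2^\circ)\rangle,\qquad A_2=W,\qquad A_3=P,\\
A_4=\langle H_1,t\rangle,\qquad A_5=\langle H_2,t\rangle,\qquad A_6=\{(b,\rho(b)):b\in B\}.
\end{gather*}
Let $a\in Q$. Then $a$ centralizes $P^\circ$, normalizes $W$, and belongs to $A_3$, $A_4$ and $A_5$. Also $(a,a)\in A_6$. So $\ad(a)$ preserves all six subgroups. The map $a\mapsto\ad(a)$ is injective because $P$ acts faithfully on $W$.

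Conversely, let $\psi\in\Aut(S;A_1,\dots,A_6)$. The group $A_1$ is infinite cyclic, so $\psi$ either fixes or inverts its generator. If $\psi$ inverted $c_1^\circ$, $c_2^\circ$ and $c_1^\circ c_2^\circ$, then $c_1$ and $c_2$ would commute. So $\psi$ fixes $P^\circ$ pointwise. By Lemma \ref{lem:partial}, there is $a\in P$ such that $\psi$ agrees with $\ad(a)$ on $W$.

The automorphism $\psi'=\ad(a)^{-1}\circ\psi$ fixes $W$ pointwise and preserves $P$. For $b\in P$, the elements $b$ and $\psi'(b)$ of $P$ therefore act on $W$ in the same way, and so they are equal. Hence $\psi$ agrees with $\ad(a)$ on all of $D(Q)$.

Since $\psi$ preserves $A_4$ and $A_5$, we have $ata^{-1}\in\langle H_i,t\rangle$ for $i=1,2$. By normal forms in $P*\langle t\rangle$, this gives $a\in H_1\cap H_2=Q$. Finally, since $\psi$ preserves $A_6$, for every $b\in B$ we have
\[
\psi(\rho(b))=\rho(\psi(b))=\rho(aba^{-1})=a\rho(b)a^{-1}.
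\]
As $\rho$ is onto, $\psi=\ad(a)$ on $S$.
\end{proof}

\section{Proof of the main theorem}\label{sec:main}

\begin{lemma}\label{lem:upper}
From a finite presentation of a group $G$ one can compute a recursive presentation of $\Out(G)$.
\end{lemma}

\begin{proof}
An endomorphism of $G$ is described by a tuple of words, the images of the generators. That two tuples describe mutually inverse endomorphisms is a finite set of equalities in $G$, hence a recursively enumerable condition. So we can effectively list all automorphisms $\varphi_0,\varphi_1,\dots$ of $G$, together with their inverses. A word in the $\varphi_i$ is trivial in $\Out(G)$ exactly when, for some $g\in G$, it agrees with $\ad(g)$ on the generators. This condition is also recursively enumerable.
\end{proof}

\begin{lemma}\label{lem:universal}
There is a finitely presented Kazhdan group $S$ and an algorithm which, given a recursive presentation of a group $D$ and one of its generators, returns a word in the generators of $S$, in such a way that these words define an embedding $D\to S$.
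\end{lemma}

\begin{proof}
Let $U$ be the free product of the groups defined by all recursive presentations, taken in a standard enumeration. Then $U$ is recursively presented. By Fact \ref{fact:embed}(1), it embeds, by computable words, in a two-generator recursively presented group. By Facts \ref{fact:embed}(2) and \ref{fact:osin}, the latter embeds in a finitely presented Kazhdan group $S$. This last embedding is specified by two fixed words.
\end{proof}

\begin{theorem}\label{thm:stronger}
There is an algorithm which, given a recursive presentation of a group $Q$, returns a finite presentation of a group $G(Q)$ such that:
\begin{enumerate}[(1)]
\item $G(Q)$ is a centerless Kazhdan group;
\item $\Aut(G(Q))\cong\Inn(G(Q))\rtimes Q$, and $\Out(G(Q))\cong Q$.
\end{enumerate}
\end{theorem}

\begin{proof}
Fix $S$ as in Lemma \ref{lem:universal}, and embed $D(Q)$ in $S$. The group $S$ is infinite and contains the involution $t$. Let $A_1,\dots,A_6$ be given by Proposition \ref{prop:stab}, and let $G(Q)$ be the group which Theorem \ref{thm:gluing} associates with these data. It satisfies (1) and (2). It is finitely presented, because $K*S^N$ is.

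The group $S$ and the exponents $r_j$ do not depend on $Q$. Hence neither do $N$, $K$ and the $X_i$ (see Context \ref{context}). Words for the generators of the $A_j$, and so of the $Y_i$, are computed from the embedding of $D(Q)$. The presentation in Definition \ref{def:G} can therefore be written down effectively.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Theorem \ref{thm:stronger} gives (1)$\Rightarrow$(3), the implication (3)$\Rightarrow$(2) is trivial, and Lemma \ref{lem:upper} gives (2)$\Rightarrow$(1).
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:complexity}]
By Lemma \ref{lem:upper} and Theorem \ref{thm:stronger}, the two problems are many-one equivalent to the isomorphism problem and the triviality problem for recursive presentations. The first is $\Sigma^1_1$, and it is $\Sigma^1_1$-hard already for computable torsion-free abelian groups, by Downey and Montalb\'an \cite{DM}. The second is $\Pi^0_2$. For a recursively enumerable set $I\subseteq\omega$, the group $\langle x_0,x_1,\dots\mid x_i\ (i\in I)\rangle$ is trivial exactly when $I=\omega$, and this condition is $\Pi^0_2$-complete.
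\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:fp2}]
Let $Q$ be countable. By Facts \ref{fact:embed}(3) and \ref{fact:osin}, the group $D(Q)$ embeds in a Kazhdan group $S$ of type $\FP_2$. Proposition \ref{prop:stab} and Theorem \ref{thm:gluing} give a Kazhdan group $G$ with $\Out(G)\cong Q$. It is obtained from $K*S^N$ by adding finitely many relations, so it is of type $\FP_2$.
\end{proof}

\begin{remark}
The groups $G(Q)$ have torsion and map onto $K\times S^N$. They also contain every finitely presented group, so their word problem is unsolvable. Our method therefore does not determine the outer automorphism groups of finitely presented simple groups, or of finitely presented residually finite groups.
\end{remark}

\end{document}
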